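\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\def\GL{\mathrm{GL}}
\def\Gr{\mathrm{Gr}}
\def\FI{\mathrm{FI}}
\def\bV{{\mathbf V}}
\def\bR{{\mathbf R}}
\def\bS{{\mathbb S}}
\def\CP{{\mathscr P}}
\def\CG{{\mathscr G}}
\def\CO{{\mathscr O}}
\def\CT{{\mathscr T}}
\def\fa{{\mathfrak a}}
\def\fh{{\mathfrak h}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}

\begin{document}

\title[Twisted commutative algebras of degree at most four]{Twisted commutative algebras of degree at most four are noetherian}
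\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A twisted commutative algebra is a commutative monoid in linear species. We prove that, over a field of characteristic zero, every such algebra with finitely many generators, all of degree at most four, is noetherian. This answers the noetherianity question of Sam and Snowden in those degrees. It applies to (a) modules over the category of finite sets and injections whose complements are divided into structured blocks of size at most four; (b) equivariant ideals and syzygies for any finite collection of tensors of order at most four; and (c) the skew-commutative analogues. We also show that the partitions occurring among the $i$-th syzygies have Durfee squares of side $O(\sqrt i)$.
\end{abstract}

\maketitle
\tableofcontents

\noindent{\small\emph{2020 Mathematics Subject Classification:} 13E05; 13A50; 13D02; 18A25; 18M80; 20C30}

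\section{Introduction}

Our aim is to show that finite generation passes to submodules for a large family of combinatorial categories built from Joyal's species \cite{Joyal}. Let $P$ be a species of sets with only finitely many structures up to isomorphism, none of them on the empty set. Write $\FI_P$ for the following category. The objects are finite sets. A morphism is an injection, together with a partition of the complement of its image and a $P$-structure on each block. For a field $k$ there is an equivalence
\begin{equation}\label{basic}
[\FI_P,\mathrm{Mod}^k]\simeq \mathrm{Mod}^{\Sym(kP)} ,
\end{equation}
where $\Sym(kP)$ is the free commutative monoid on the linear species $kP$. Commutative monoids in linear species are called \emph{twisted commutative algebras}. Theorem~\ref{main} below implies that the categories \eqref{basic} are locally noetherian when $k$ has characteristic zero and the blocks have at most four elements.

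When the only structure is a singleton, $\FI_P$ is the category $\FI$ of finite sets and injections. Church, Ellenberg and Farb \cite{CEF} showed that an $\FI$-module which extends to partial injections is induced from a species. Lack and Street \cite{LS} explained this as an equivalence of Dold--Kan type; see \cite{Walde,Li} for later results of that kind. General $\FI$-modules are not induced. What survives is that a finitely generated module has a resolution by finitely generated induced ones. This is the noetherian property \cite{Sn13,CEF,CEFN}, and representation stability rests on it. Sam and Snowden asked whether it holds for every finitely generated twisted commutative algebra in characteristic zero; see \cite{SS12,NSS16}.

Snowden \cite{Sn13} settled the case of generators of degree one. Nagpal, Sam and Snowden treated $\Sym(\Sym^2)$, $\Sym(\Lambda^2)$ and the two-sorted algebra $\Sym(V\otimes W)$ in \cite{NSS16}, and the skew-commutative analogues of the first two in \cite{NSS19}. As far as I know, the question has remained open for two quadratic forms and for one cubic form. The corresponding statement for closed subsets was proved by Derksen, Eggermont and Snowden \cite{DES} for cubics, and by Draisma \cite{Draisma} in all degrees. It controls ideals only up to radical. The hypothesis on $k$ is needed, since Ganapathy \cite{Ga} has found non-noetherian algebras with quadratic generators in characteristic two.

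Three ideas are taken from earlier work. From \cite{NSS16} comes the plan of studying a module at the generic point of its support, and of deducing finite generation from finiteness of Koszul homology. The differentiation of a relation of least degree, which we use twice, is Draisma's \cite{Draisma}. The shift argument of Section~\ref{free} adapts Nagpal's argument for $\FI$-modules \cite{Nagpal} and Snowden's description of generic modules over a free algebra \cite{Sn21}; see also \cite{Ga26}.

The main new ingredient is a way to measure syzygies. We bound the Durfee squares of their partitions, and not their degrees. This measure is unaffected by adjoining or removing a bounded algebra. It also bounds cohomological degrees on a Grassmannian, so that the geometric technique of Kempf, Lascoux and Weyman \cite{Weyman} can be applied inductively to arbitrary modules. The Grassmannians have to be super Grassmannians, because prime ideals are only visible on super vector spaces \cite{Sn24}. Degree four needs a further argument, since a sum of products of quadratic forms need not vanish on any subspace of finite codimension.

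The proof is arranged as follows. Section~\ref{setting} reduces the problem to prime algebras whose proper quotients are already understood. Section~\ref{examples} introduces the algebras used in the induction. Section~\ref{subspace} attaches a subspace of finite codimension to a prime algebra, and Section~\ref{reduction} shows how to descend from the corresponding Grassmannian. The facts about Grassmannians needed there are proved in Appendix~\ref{app}. Section~\ref{free} treats the case in which the tensors involved are independent. Section~\ref{rest} treats the other cases and completes the proof. Applications follow in Section~\ref{applications}. I have not been able to settle degrees five and higher, and Section~\ref{five} locates the difficulty.

\section{The setting}\label{setting}

Let $k$ be a field of characteristic zero. All vector spaces, subspaces, rings, groups and schemes are $\mathbb Z/2$-graded, and the sign rule is understood. Put $\bV=k^{\infty|\infty}=\bigcup_m k^{m|m}$. The phrase ``for large $V$'' refers to the subspaces $V=k^{m|m}$.

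A \emph{species} $M$ is a sequence of representations $M_n$ of the symmetric groups. We identify it with the functor $M(V)=\bigoplus_n (M_n\otimes V^{\otimes n})_{\mathfrak S_n}$, and we also write $V$ for the identity functor. Tensor products are formed pointwise. We use the following facts from \cite{BR}. The simple species are the Schur functors $S_\lambda$ and their parity shifts. Subspecies of $M$ correspond to $\mathfrak{gl}(\bV)$-submodules of $M(\bV)$. Finally, $S_\lambda(k^{r|s})\ne0$ if and only if $\lambda_{r+1}\le s$; we then say that $\lambda$ lies in the $(r|s)$-\emph{hook}.

The second fact has a consequence used several times. If $X\subseteq M\otimes N$ is a subspecies, then the coefficients of the elements of $X(\bV)$, with respect to a basis of $N(\bV)$, span a subspecies of $M$.

The \emph{rank} $\rk M$ is the least $r$, possibly infinite, such that all partitions occurring in $M$ lie in the $(r|r)$-hook. It is the largest side of a Durfee square. The \emph{shift} by a finite-dimensional space $W$ is $M^W(V)=M(V\oplus W)$. We have
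\[
\rk(M\otimes N)\le \rk M+\rk N,\qquad \rk M^W\le \rk M,\qquad \rk M\le\sqrt{\deg M},
\]
where $\deg M$ is the largest degree occurring.

We shall also meet species $M(V_1,\dots,V_t)$ in several \emph{sorts}. Their rank is that of the diagonal $M(V,\dots,V)$. The definitions below apply to them, with $\bV$ substituted for every sort.

An \emph{algebra} is a finitely generated commutative monoid $A$ in species. Each $A(V)$ with $V$ finite-dimensional is a noetherian ring. A \emph{generating species} is a map $P\to A$ which generates $A$ over its degree zero part $A_0$, where $P$ has finite length and lies in positive degrees.

Given any map $P\to A$ with $P$ of finite length, and an $A$-module $M$, let $H_i(P;M)$ be the homology of the Koszul complex $M\otimes\Lambda^\bullet P$. Call $M$ \emph{$P$-tame} when there is a constant $c$ such that
\[
\rk H_i(P;M)\le c\sqrt{i+1}\qquad\text{for all } i\ge 0.
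\]

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] If two terms of a short exact sequence are $P$-tame, so is the third.
\item[(b)] A $P$-tame module is $(P\oplus Q)$-tame.
\item[(c)] All generating species $P$ give the same notion, which we call \emph{tame}.
\item[(d)] If $M$ is finitely generated and tame, and $P$ is a generating species, then each $H_i(P;M)$ is finitely generated over $A_0$. Moreover, every surjection onto $M$ from a finitely generated module has finitely generated kernel.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is clear. For (b), there is a spectral sequence from the $H_a(P;M)\otimes\Lambda^bQ$ to $H_{a+b}(P\oplus Q;M)$. If $P$ and $Q$ are generating species, then $Q\to A$ lifts to $A\otimes P$. A change of variables gives $H_*(P\oplus Q;M)\cong H_*(P;M)\otimes\Lambda^*Q$, which proves (c).

For (d), each $H_i(P;M)(V)$ is a finitely generated $A_0$-module. Since $H_i(P;M)$ has finite rank, a single $V$ detects all its constituents. The last assertion follows from the long exact sequence and the graded Nakayama lemma.
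\end{proof}

Call an algebra \emph{good} when all its finitely generated modules are tame. A good algebra is noetherian by (d), and its quotients are good. Call an algebra \emph{linear} when it has the stronger property that $\deg H_i(P;M)\le c_M(i+1)$ for every finitely generated $M$. This too is independent of the generating species.

An algebra is \emph{prime} when it is non-zero and products of non-zero ideals are non-zero. We need the following results of Snowden.

\begin{theorem}[\cite{Sn24}]\label{spectrum}
If $B$ is prime and $X\subseteq B$ is a non-zero subspecies, then $X(\bV)$ contains an element which is not nilpotent. In any algebra, the intersections of prime ideals satisfy the ascending chain condition.
\end{theorem}

Snowden's species are purely even. The statement above follows by passing to the even subalgebra, which is finitely generated: a simple subspecies $X$ lies in a prime ideal exactly when the even species $X^2$ does.

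\begin{lemma}\label{devissage}
Suppose every prime quotient of $A$ is good. Then each finitely generated $A$-module has a finite filtration whose factors are finitely generated modules over prime quotients. In particular $A$ is good, and it is linear if its prime quotients are.
\end{lemma}
\begin{proof}
By Theorem~\ref{spectrum} there are finitely many minimal primes. They are finitely generated by Lemma~\ref{formal}(d), and so is their product $\fa$. If $\fa$ were not nilpotent, there would be an ideal maximal among those containing no power of $\fa$. That ideal would be a prime not containing $\fa$, which is impossible. So a finite product of finitely generated primes is zero.
\end{proof}

Call a prime algebra \emph{critical} when all its proper quotients are good. By the lemma and the chain condition, \emph{an algebra is good as soon as all its critical quotients are good.} The same holds with ``linear'' in place of ``good'' throughout.

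A module over a prime algebra is \emph{torsion} when each simple subspecies is killed by a non-zero ideal. Torsion modules form a Serre subcategory. A finitely generated torsion module is killed by a single non-zero ideal. Over a critical algebra it is therefore tame.

\begin{lemma}\label{compare}
Let $B$ be critical, and let $M\to L$ be a map of finitely generated modules with torsion kernel and cokernel. If $L$ is tame, so is $M$.
\end{lemma}
\begin{proof}
The cokernel is tame, so the image is tame. The kernel is then finitely generated by Lemma~\ref{formal}(d), and so is tame.
\end{proof}

\begin{lemma}\label{torsion}
Let $B$ be prime, in any number of sorts. Suppose $hx=0$, where $x\in M(V)$, and $h\in B(V)$ is even and not nilpotent. Then the top homogeneous component of $x$ generates a torsion module. Consequently $h$ is not a zero divisor in $B(\bV)$, and the nilradical of $B(\bV)$ is prime.
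\end{lemma}
\begin{proof}
Apply the diagonal $V\to V\oplus V'$, where $V'$ is a copy of $V$, and expand by degree in $V'$. We get $(\sum h_j)(\sum x_j)=0$ with $h_0=h$. By induction $h^{j+1}x_j=0$. For $n=\deg x$, the element $x_n$ is a copy in $M(V')$ of the top component of $x$. The spaces $V$ and $V'$ can be mapped to $\bV$ independently. So the ideal generated by $h^{n+1}$ kills the module generated by $x_n$.
\end{proof}

A \emph{point} of $A$ is a homomorphism $\xi\colon A(\bV)\to K$ to an algebraically closed field. We extend it linearly to $\bV_K=K\otimes\bV$, so that it can be restricted to subspaces of $\bV_K$. The largest ideal $\fp(\xi)$ of $A$ which vanishes at $\xi$ is prime. Call $\xi$ \emph{faithful} when $\fp(\xi)=0$. A prime algebra has a \emph{generic point}, whose kernel is the nilradical. The generic point is faithful by Theorem~\ref{spectrum}.

\section{Basic examples}\label{examples}

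\begin{example}
An algebra is \emph{bounded} when it has finite rank. Algebras generated in degrees at most one are bounded, by the Cauchy formula. A bounded algebra is good, since the terms of the Koszul complex already have rank $O(\sqrt i)$.
\end{example}

Let $D$ be an algebra in sorts $V_1,\dots,V_t$. Its generators may be regarded as multilinear forms with values in $D$. The \emph{flattening} in the sort $V_a$ is the matrix of all their values, arranged as follows. The rows are indexed by a basis of $V_a$. A column is specified by a generator, an argument of sort $V_a$, and basis vectors for the other arguments. The \emph{support} $E_a$ of a point $\xi$ is the quotient of $\bV_K$ by the kernel of this matrix at $\xi$. The supports are the smallest quotients through which $\xi$ factors.

\begin{lemma}\label{support}
\begin{enumerate}
\item[(a)] If the partitions of $D$ in the sort $V_a$ lie in the $(r|s)$-hook, then $\dim E_a\le(r|s)$ at every point.
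\item[(b)] Let $\xi$ be faithful with finite-dimensional supports, and choose $k$-forms $E=(E_a)$ for them. Put
\[
O=\Sym\Big(\bigoplus_a V_a\otimes E_a^*\Big),\qquad G=\prod_a\GL(E_a).
\]
Then the partitions of $D$ in the sort $V_a$ lie in the $(\dim E_a)$-hook. For large $V$ there is an even $h\in D(V)$ with $\xi(h)\ne0$ and the following properties. Over $D(V)[1/h]$, the kernel of each flattening is a direct summand with free quotient of rank $\dim E_a$. The canonical map $D(V)\to D(E)\otimes O(V)$ becomes a trivial $G$-torsor when $h$ is inverted.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose the even part of $E_a$ has dimension greater than $r$. Take a minor on $r+1$ even rows which is non-zero at $\xi$, and replace its row vectors by new basis vectors. The $(s+1)$-th power of the result is non-zero. It spans a copy of $S_\mu(k^{r+1})$ in a shift of $D$, where $\mu$ is the rectangle with $r+1$ rows and $s+1$ columns. This is a contradiction. The odd part is treated in the same way.

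(b) The point $\xi$ factors through a homomorphism $D\to K\otimes O$, which is therefore injective. The Cauchy formula gives the first assertion. In each flattening choose a square block of size $\dim E_a$ which is invertible at $\xi$. Choose $h$ so that these blocks become invertible with it.

Over $K\otimes O(V)$ the flattening factors through a free module of rank $\dim E_a$. So the Schur complement of the block vanishes there, and hence over $D(V)[1/h]$. This gives the free quotients. A lift of a point $y$ of $D(V)[1/h]$ consists of maps $\ell_a\colon V_a\to E_a$ and a point of $D(E)$ which they pull back to $y$. Invertibility of the block forces $\ell_a$ to be surjective, with the same kernel as the flattening. So the lifts correspond to the trivializations of the free quotients.
\end{proof}

\begin{example}
Let $\bS$ be the family of Schur functors $S_\lambda$ with $1\le|\lambda|\le3$. Let $D$ be a bounded algebra with one sort $V_\lambda$ for each of them. Substituting $S_\lambda(V)$ for $V_\lambda$ gives an algebra $D\circ\bS$, which we call \emph{composite}. Bounded algebras are composite, and so is $\Sym Q$ when $\deg Q\le3$. Composite algebras are closed under tensor products and shifts.

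For $P$ of finite length and concentrated in degree four, an algebra \emph{of type} $P$ is one of the form $(D\circ\bS)\otimes\Sym P$. The algebras of type $P$ are closed under shifts, and under tensoring with composite algebras.
\end{example}

Our last examples are the points of free algebras. A point of $\Sym S$, with $S$ simple of degree $d$, is a $d$-linear form $F$ on $\bV_K$. We say $F$ has \emph{finite strength} when it is a finite sum of products of forms in fewer arguments. For $d=1$ this means $F=0$. Consider the restriction of such an $F$ to the common kernel of the linear factors, which has finite codimension. It is zero if $d\le3$. It is a sum of products of two bilinear forms if $d=4$. The next lemma is the graded form of a result of Bik, Draisma and Eggermont \cite{BDE}.

\begin{lemma}\label{strength}
If a $K$-linear point $\xi$ of $K\otimes\Sym P$ with values in $K$ is not faithful, then its restriction to some simple $S\subseteq K\otimes P$ has finite strength. Conversely, a form of finite strength is not a faithful point of $\Sym S$.
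\end{lemma}
\begin{proof}
Take a simple $X\subseteq\fp(\xi)$ of least degree. Let $d$ be the largest degree of a generator occurring in $X$. The partial derivatives of the elements of $X(\bV)$ with respect to generators of degree $d$ span a non-zero subspecies of smaller degree. So there are a finite-dimensional $W\subset\bV$ and $f\in X(W)$ whose differential at $\xi$ has a non-zero component $u\in K\otimes P_d(W)$.

For a generic linear map $g\colon W\to\bV$ we have $\xi((1+g)f)=0$. The part of degree $d$ in $g$ expresses $\xi(gu)$ as a finite sum of products of polynomials in $g$ of smaller degree. Let $S$ be simple in the subspecies generated by $u$. The corresponding form is a linear combination of polarizations of $\xi(gu)$, so it has finite strength.

Conversely, a form of finite strength factors through a homomorphism $\Sym S\to\Sym Q$ with $\deg Q<\deg S$. Comparing Krull dimensions on $k^{m|m}$ for large $m$, we see that this homomorphism is not injective.
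\end{proof}

\section{The distinguished subspace}\label{subspace}

Let $B$ be prime with generic point $\xi$. For a subspecies $X\subseteq B\otimes V$, let $X(\xi)\subseteq\bV_K$ be the span of the values at $\xi$ of the elements of $X(\bV)$.

\begin{lemma}\label{codim}
If $X\ne0$, then $X(\xi)$ has finite codimension. For large $V$, the space $X(\xi)\cap V_K$ is spanned by values of elements of $X(V)$.
\end{lemma}
\begin{proof}
Since $\xi$ is faithful, some $z\in X(W)$ has a non-zero value $u$. Let $V\supseteq W$ and $g\in\mathfrak{gl}(V)$. The value of $gz$ is congruent to $\pm gu$ modulo $W_K$. So the values of $X(V)$ span $V_K$ modulo $W_K$. For large $V$ their span also contains $X(\xi)\cap W_K$.
\end{proof}

The same proof applies in one sort of a two-sorted algebra, at any faithful point.

For $\bR\subseteq\bV_K$ of finite codimension, pull $\xi$ back along the sum map $\bV_K\oplus\bR\to\bV_K$. This gives a point $\xi_\bR$ of the two-sorted algebra $B(V\oplus V')$. Put $\fp_\bR=\fp(\xi_\bR)$. These ideals increase as $\bR$ decreases. They satisfy the ascending chain condition. Indeed, the diagonal of $\fp_\bR$ is the prime ideal of $B(V\oplus V)$ belonging to the point obtained from the two projections of $\bV_K\oplus\bR$.

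\begin{proposition}\label{stable}
There is a non-zero $X\subseteq B\otimes V$ such that, with $\bR=X(\xi)$, we have $\fp_{\bR'}=\fp_\bR$ for all $\bR'\subseteq\bR$ of finite codimension.
\end{proposition}
\begin{proof}
Choose $X\ne0$ with $\fp=\fp_\bR$ maximal, and put $C=B(V\oplus V')/\fp$. Suppose the assertion fails. Descending by one hyperplane at a time, we find $\bR_1\subseteq\bR$ and a homogeneous linear form $\ell$ on $\bR_1$ such that
\[
\fp_{\bR_1}=\fp,\qquad \fq:=\fp_{\ker\ell}\ne\fp .
\]
Adjoin freely to $C$ a linear form in the sort $V'$, of the parity of $\ell$. Let $C[\ell]$ be the quotient by the ideal of the point $(\xi_{\bR_1},\ell)$. It is prime and contains $C$.

First we show that $\ell$ satisfies a relation over $C$. Take a homogeneous $f$ in $\fq$ but not in $\fp$. Substitute $\ell(e)v-\ell(v)e$ for each of its arguments $v$ of sort $V'$, where $e$ is a new vector with $\ell(e)$ even. The new arguments lie in $\ker\ell$, so the result vanishes in $C[\ell]$. It is a non-zero polynomial, because putting all $\ell(v)=0$ leaves $\ell(e)^nf$ for some $n$.

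Next we show that $\ell$ satisfies a linear relation. Among the relations of least degree in $\ell$, one has a partial derivative $h$, with respect to some $\ell(w)$, which is not nilpotent in $C[\ell]$. Apply to this relation the derivation taking $w$ to a new vector $v$ of the same parity. We obtain
\[
h\,\ell(v)=\sum_{j=1}^t\lambda_j(v)\,m_j ,
\]
where the $\lambda_j(v)$ lie in $C$, and neither $t$ nor the monomials $m_j$ in $\ell$ depend on $v$. Take new vectors $v_0,\dots,v_t$. The value of $C$ on finite-dimensional spaces becomes artinian when localized at its nilradical. Counting lengths, we find $a_0,\dots,a_t$ in $C$, not all zero, with $\sum_ia_i\lambda_j(v_i)=0$ for all $j$. Lemma~\ref{torsion} gives $\sum_ia_i\ell(v_i)=0$. So the kernel $X'$ of $C\otimes V'\to C[\ell]$ is non-zero.

By Lemma~\ref{codim}, $\bR''=X'(\xi_\bR)$ has finite codimension. Substitute elements of $X'$ for the arguments of sort $V'$ in elements of $\fq$. The results span a subspecies of $C$. It vanishes at the faithful point $\xi_{\bR_1}$, because $X'(\xi_{\bR_1})\subseteq\ker\ell$. So it is zero, and evaluating at $\xi_\bR$ gives $\fq\subseteq\fp_{\bR''}$.

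Finally, lift $X'$ to $B(V\oplus V')\otimes V'$ and substitute elements of $X$ for all vectors of sort $V'$. The results span a subspecies $X''\subseteq B\otimes V$ with $X''(\xi)=\bR''$. This contradicts the maximality of $\fp$.
\end{proof}

\section{Reduction of the problem}\label{reduction}

For a finite-dimensional space $E$, let $\Gr(V)$ be the Grassmannian of quotients of $V$ isomorphic to $E$. Appendix~\ref{app} describes a category $\CP$ of homogeneous sheaves on these Grassmannians. An object of $\CP$ is a functor of a surjection $V\to E$ with kernel $R$. Its \emph{rank} is its rank as a species in $R$. Every species in $V$ is an object of $\CP$.

Let $B$ be prime with generic point $\xi$. A quotient algebra $\CO$ of $B$ in $\CP$ defines closed subschemes $Y(V)\subseteq\Gr(V)\times\Spec B(V)$. Call $\CO$ a \emph{model} when, for large $V$, the fibre of $Y(V)$ over $\xi$ is a single reduced point.

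\begin{example}\label{model}
Let $X\subseteq B\otimes V$ be non-zero, put $\bR=X(\xi)$, and let $E$ have the dimension of $\bV_K/\bR$. The equations which say that $X\to B\otimes E$ is zero define a model, by Lemma~\ref{codim}. It remains a model if we impose further equations which hold at $(\bR,\xi)$.
\end{example}

\begin{proposition}\label{descent}
Let $B$ be critical, with generating species $P$ and a model $\CO$. Suppose that $M\otimes_B\CO$ is $P$-tame in $\CP$ for every finitely generated $M$. Then $B$ is good.

If moreover the proper quotients of $B$ are linear, and each $H_i(P;M\otimes_B\CO)$ has degree at most $c_M(i+1)$, then $B$ is linear.
\end{proposition}

By Lemma~\ref{formal}(b), the first hypothesis holds whenever $\CO$ is good as an algebra in the variable $R$.

\begin{proof}
We first show that $\pi\colon Y(V)\to\Spec B(V)$ is an isomorphism over a neighbourhood of $\xi$, for large $V$. It is proper, and its fibre is one reduced point. So it is a closed immersion over such a neighbourhood. The kernel of $B\to\Gamma\CO$ vanishes at $\xi$, and so is zero. By Proposition~\ref{grass}(c), $B(V)\to H^0(Y(V),\CO)$ is injective, which proves the claim.

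Let $T$ be a non-zero typical representation $S_\mu E$, and let $\mathfrak t$ be the ideal generated by the image of $\Gamma_T(\CO)\otimes T\to\CO$. This ideal is typical. Over the neighbourhood just found, $T^*\otimes\CO$ is generated by its global sections, so $\mathfrak t$ is the unit ideal there. By Proposition~\ref{grass}(c) and Lemma~\ref{torsion}, the module $\Gamma(\CO/\mathfrak t)$ is torsion. Hence there is a non-zero finitely generated ideal $\fa\subseteq B$ with $\fa\CO\subseteq\mathfrak t$.

Let $M$ be finitely generated, and put
\[
\CG=\fa(M\otimes_B\CO)=\ker\big(M\otimes_B\CO\to(M/\fa M)\otimes_B\CO\big).
\]
Then $\CG$ is typical and $P$-tame. Proposition~\ref{grass}(c) and Lemma~\ref{torsion} show that $\mathrm R^j\Gamma\CG$ is torsion for $j>0$. They also show that $\fa M\to\Gamma\CG$ has torsion kernel and cokernel.

Put $\CT_i=H_i(P;\CG)$. It has rank $O(\sqrt i)$, and so is finitely generated over $B_0$, as in Lemma~\ref{formal}(d). Let $N=\mathrm R\Gamma\CG$. By Proposition~\ref{grass}(a) there is a spectral sequence
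\[
\mathrm R^j\Gamma\CT_i\ \Longrightarrow\ H_{i-j}(P;N).
\]
By Proposition~\ref{grass}(b), the term on the left has rank $O(\sqrt i)$, and vanishes unless $j\le c\sqrt{i+1}$. Thus only terms with $i\le2|n|+c'$ contribute to $H_n(P;N)$. It follows that $H_n(P;N)$ is finitely generated over $B_0$, has rank $O(\sqrt n)$, and vanishes for $n\ll0$.

Say $H_n(P;N)=0$ for $n<-t$. Then $H^jN=0$ for $j>t$. Otherwise a class of least degree among all these $H^jN$ would survive in some $H_{-j}(P;N)$. So $H_0(P;H^tN)=H_{-t}(P;N)$, and $H^tN$ is finitely generated. If $t>0$ it is also torsion, and therefore tame. We may then replace $N$ by its truncation in degrees less than $t$, without losing the properties of $H_*(P;N)$.

Repeating this, we find that $\Gamma\CG$ is finitely generated and tame. By Lemma~\ref{compare}, $\fa M$ is tame, and hence so is $M$. The functor $\mathrm R\Gamma$ preserves degrees, so the same argument proves the second assertion.
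\end{proof}

\begin{corollary}\label{linear}
Every bounded algebra, in any number of sorts, is linear.
\end{corollary}
\begin{proof}
Passing to the diagonal, we may assume there is one sort. It suffices to treat a bounded prime $B$ whose proper quotients are linear. Let $E$ have the dimension of the support of $\xi$. Then $\CO=B(E)$ is a model, because a quotient of that dimension through which $\xi$ factors must be the support.

The module $M\otimes_B\CO$ is finitely generated over $B(E)$. Its total Koszul homology with respect to the finite-dimensional even part of $P(E)$ therefore has bounded degree. The spectral sequence of Lemma~\ref{formal}(b) now gives $\deg H_i(P;M\otimes_B\CO)\le c(i+1)$.
\end{proof}

The next lemma is a converse to Lemma~\ref{formal}(b).

\begin{lemma}\label{remove}
Let $P\oplus Q$ be a generating species of $A$, and suppose $D=A/(P)$ is bounded. Then every tame module $M$ is $P$-tame.
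\end{lemma}
\begin{proof}
Put $A'=A_0\otimes\Sym Q$ and $N=M\otimes\Lambda^\bullet P$. The $A'$-modules $H_iN$ are $D$-modules. By Corollary~\ref{linear}, $D$ has a resolution by modules $A'\otimes U_j$ with $\deg U_j\le cj$. Put $L=N\otimes^{\mathrm L}_{A'}D$. Filtering $D$ by degree, we see that $H_nL$ is built from subquotients of the $\Tor^{A_0}_{n-a}(H_a(P\oplus Q;M),D)$. So it has rank $O(\sqrt n)$.

Now use the spectral sequence $\Tor_j^{A'}(H_iN,D)\Rightarrow H_{i+j}L$, whose terms with $j=0$ are the $H_iN$. Each simple constituent of $H_iN$ occurs in $H_iL$, or in $H_{i-j}N\otimes U_{j+1}$ for some $j\ge1$. By induction it occurs, up to parity, in $H_aL\otimes V^{\otimes m}$ with $a\le i$ and $m\le2ci$. So $\rk H_iN=O(\sqrt i)$.
\end{proof}

We shall also need to adjoin constants, that is, even variables of degree zero.

\begin{lemma}\label{constants}
Let $B$ be critical. If $B$ embeds in a good quotient $C$ of $B[c_1,\dots,c_m]$, then $B$ is good.
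\end{lemma}
\begin{proof}
By Lemma~\ref{compare} it suffices to treat a finitely generated torsion-free module $M$. The module $\widetilde M=M\otimes_BC$ is tame. Order the monomials $c^\alpha$ by degree and then lexicographically. This filters $C$ with factors $B/J_\alpha$, and $\widetilde M$ with factors $M/N_\alpha$. We have $J_\alpha M\subseteq N_\alpha$, and $N_\alpha\subseteq N_\beta$ when $c^\alpha$ divides $c^\beta$.

Let $I=\{\alpha: J_\alpha=0\}$, which is not empty. The map $\bigoplus_{\alpha\in I}Bc^\alpha\to C$ is injective with torsion cokernel. So $\bigoplus_{\alpha\in I}Mc^\alpha\to\widetilde M$ has torsion kernel, and is injective. For $\beta\in I$, the module $N_\beta c^\beta$ lies in the preceding stage of the filtration. That stage is torsion modulo the sum of the $Mc^\alpha$ with $\alpha\in I$ and $\alpha<\beta$. So $N_\beta=0$.

Thus the cokernel of $\bigoplus_{\alpha\in I}Mc^\alpha\to\widetilde M$ is filtered by the $M/N_\beta$ with $\beta\notin I$. These are torsion, hence tame and noetherian. Only finitely many different $N_\beta$ occur, since otherwise Dickson's lemma would give an infinite ascending chain of them. So the cokernel is tame. Therefore $\bigoplus_{\alpha\in I}Mc^\alpha$ is tame, and so is $M$.
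\end{proof}

\section{The case $B=D\circ\bS$}\label{free}

In this section $\bS$ may be any finite family of Schur functors $S_\lambda$ of positive degree.

\begin{proposition}\label{independent}
Let $D$ be a bounded algebra with a faithful point. If $B=D\circ\bS$ is critical, then it is good.
\end{proposition}
\begin{proof}
Take $E=(E_\lambda)$, $O$ and $G$ as in Lemma~\ref{support}. Put
\[
Q=\bigoplus_\lambda S_\lambda\otimes E_\lambda^*,\qquad \widetilde B=D(E)\otimes\Sym Q .
\]
For large $V$, the map $B(V)\to\widetilde B(V)$ is a trivial $G$-torsor over a non-empty open set. By Lemma~\ref{torsion}, the functor $N\mapsto N^G$ from $G$-equivariant $\widetilde B$-modules to $B$-modules is therefore exact modulo torsion. For the same reason, $M\to(M\otimes_B\widetilde B)^G$ has torsion kernel and cokernel.

Let $N$ be a finitely generated equivariant module. Then $N^G$ has a finitely generated submodule $L$ with torsion quotient. To see this, take $V$ large enough to contain generators of $N$, and take finitely many invariants which generate $N(V)$ over the open set. Call $N$ \emph{admissible} when $L$ is tame. This does not depend on $L$, since two choices may be compared with their sum. By Lemma~\ref{compare}, it suffices to prove that every $N$ is admissible.

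Consider an exact sequence $0\to N_1\to N_2\to N_3\to0$ of finitely generated equivariant modules, with $N_3$ admissible. Then $N_1$ is admissible if and only if $N_2$ is. Indeed, the image in $N_3^G$ of a choice of $L$ for $N_2$ is tame, so its kernel is finitely generated and is a choice of $L$ for $N_1$.

Next, $N=\Sym Q\otimes T$ is admissible for each finitely generated equivariant $D(E)$-module $T=\bigoplus_\mu S_\mu\otimes T_\mu$. For we may take $L=\bigoplus_\mu S_\mu\otimes(L_\mu\circ\bS)$, where $L_\mu$ is a large finitely generated $D$-submodule of $(O\otimes T_\mu)^G$. Koszul homology commutes with substitution of $\bS$. By Corollary~\ref{linear}, the $i$-th Koszul homology of $L$ has degree $O(i)$, and hence rank $O(\sqrt i)$.

Now suppose $N$ is generated in degrees at most $d$, and let $T$ be the degree $d$ part of $N/QN$. We use induction on $d$, and then noetherian induction on $T$. The submodule generated in smaller degrees is admissible. So we may assume that $N$ is a proper quotient of $\Sym Q\otimes T$. Choose a non-zero relation $z\in\Sym Q(U)\otimes T(U)$, with $U$ finite-dimensional.

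A point of $\Sym Q(W)$ is a family of linear maps $S_\lambda(W)\to E_\lambda$. Write $\partial S(U)\otimes U'$ for the part of $S(U\oplus U')$ which is linear in $U'$. Put
\[
W=U\oplus\bigoplus_\lambda E_\lambda\otimes\partial S_\lambda(U)^* .
\]
Let $x$ be the point given by evaluation on the summand $\partial S_\lambda(U)\otimes E_\lambda\otimes\partial S_\lambda(U)^*$ of $S_\lambda(W)$, and by zero on the other summands. It is $G$-invariant. Since $S_\lambda(U)\to\partial S_\lambda(U)\otimes U$ is injective, the universal point of $\Sym Q(U)$ is the pullback of $x$ along a linear map $g\colon U\to W$ with coefficients in $\Sym Q(U)$.

Define $\sigma\colon\widetilde B(V\oplus W)\to\widetilde B(V)$ to be the identity on $\widetilde B(V)$, to be $x$ on $Q(W)$, and to be zero on the mixed summands of $Q(V\oplus W)$. Put
\[
\Sigma N=N^W\otimes_{\widetilde B^W}\widetilde B .
\]
This equivariant module is a quotient of $\Sym Q\otimes T^W$. The natural map $\iota\colon N\to\Sigma N$ has cokernel generated in degrees less than $d$, so the cokernel is admissible. Apply $(1,g)\colon U\to U\oplus W$ to $z$. This shows that the coefficients of $z$, which are elements of $T(U)$, vanish in $\Sigma N/Q\Sigma N$. So the degree $d$ part of $\Sigma N/Q\Sigma N$ is a proper quotient of $T$, and $\Sigma N$ is admissible. Hence the image of $\iota$ is admissible. By Lemma~\ref{compare}, it remains to show that $(\ker\iota)^G$ is torsion.

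Take $m\in(\ker\iota)^G(V)$. Let $\overline Q$ be the sum of the summands of $Q(V\oplus W)$ of positive degree in $W$. Then $m$ lies in the submodule of $N(V\oplus W)$ generated by multiples of the elements $p-\sigma(p)$, for $p\in\overline Q$. Put $W'=\partial Q(V\oplus W)^*$ and $V'=V\oplus W\oplus W'$. Consider the closed subscheme
\[
\mathcal X\subseteq\Spec\Sym Q(V')\times\Hom(W,V')
\]
of pairs $(y,w)$ such that $y((1,w)p)=\sigma(p)$ for all $p\in\overline Q$. The map $(1,w)$ is the identity on $V$. So $m$, regarded as an element of $N(V')$, becomes zero when pulled back to $\mathcal X$.

Let $w$ be the inclusion. Let $y$ be $x$ on $Q(W)$, evaluation on $\partial Q(V\oplus W)\otimes W'$, and zero elsewhere. Then $(y,w)\in\mathcal X$. The Jacobian of the equations in the directions $\Hom(W,W')$ is the derivative $\overline Q\to\partial Q(V\oplus W)\otimes W$, which is injective by Euler's identity. So $\mathcal X$ is smooth over $\Spec\Sym Q(V')$ at $(y,w)$. By faithful flatness, $m$ is killed by an even element of $\Sym Q(V')$ which is non-zero at $y$.

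Enlarge $V'$ if necessary. The nilradical of $\widetilde B(V')$ is prime, and $m$ vanishes at that prime. By faithful flatness of the torsor, $m$ vanishes at the generic point of $B(V')$. Lemma~\ref{torsion} completes the proof.
\end{proof}

\section{The remaining cases}\label{rest}

We begin with a relation on a generator of degree four.

\begin{proposition}\label{quartic}
Suppose all algebras of type $P$ are good. Let $S$ be simple of degree four, and let $Z$ be a proper quotient of $\Sym S$. Then $Z\otimes A$ is good for every $A$ of type $P$.
\end{proposition}
\begin{proof}
By Lemma~\ref{devissage} and the chain condition, we may assume that $Z$ is prime and that the assertion holds for its proper quotients. It then suffices to treat a critical quotient $B$ of $Z\otimes A$ which contains $Z$. The generic point $\xi$ of $B$ restricts to a quadrilinear form $F$. This is a faithful point of $Z$, and it has finite strength by Lemma~\ref{strength}.

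Suppose first that some restriction of $F$ to a subspace of finite codimension is not faithful. Take $X$ and $\bR$ as in Proposition~\ref{stable}. Then $\fq=\fp(F|_\bR)$ is a non-zero ideal of $Z$. Impose the equations $\fq(R)$ on the model of Example~\ref{model}. As an algebra in $R$, the resulting model is a quotient of
\[
(Z/\fq)\otimes\Sym(S^E/S)\otimes A^E ,
\]
which is good. So $B$ is good by Proposition~\ref{descent}.

Suppose now that all these restrictions are faithful. On a subspace of finite codimension we can write
\[
F=F_1+F_2+F_3 ,
\]
where the summands have finite rank as matrices for the divisions $12|34$, $13|24$ and $14|23$ of the arguments. Choose the subspace and the decomposition so that the sum $\rho$ of these matrix ranks is least. The rows and columns of $F_t$ are bilinear forms. By minimality, no non-zero form in the row space or column space of $F_t$ has finite rank.

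Let $C$ be the free algebra on three quadrilinear forms, modulo the ideal of the point $(F_1,F_2,F_3)$. Then $Z\subseteq C$. The two-sorted algebra $D_t=\Sym(V_1\otimes V_2)/\fp(F_t)$ is bounded, by Lemma~\ref{support}(b); here the generator is given the parity of $F_t$. The algebra $C$ is a quotient of the composite algebra $\bigotimes_tD_t(V^{\otimes2},V^{\otimes2})$. So $C\otimes A$ is good. At every point of $C$, the three matrix ranks are at most those of the $F_t$.

We need the following observation.
\begin{itemize}
\item[$(*)$] If $G_1+G_2+G_3=0$, where the $G_t$ have matrix rank at most $2\rho$ for the three divisions, then all forms in their row and column spaces have rank at most $8\rho^2$.
\end{itemize}
Indeed, fixing the last two arguments of $G_2$ or $G_3$ gives a bilinear form of rank at most $2\rho$. So the columns of $G_1$ have rank at most $4\rho$, and at most $2\rho$ of them span the column space. The other cases are symmetric.

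\emph{The algebra $\overline C=C/Z_+C$ is bounded.} By $(*)$, each of its points has finite-dimensional support. So its prime quotients are bounded, and Lemma~\ref{devissage} gives a finite filtration of $\overline C$ by species of finite rank.

\emph{The $Z$-module $C/Z$ is torsion.} Consider the points $(G_1,G_2,G_3)$ of $\Spec C(V)$ at which the ranks are those of the $F_t$, and at which no non-zero form in a row or column space has rank at most $8\rho^2$. They form an open set. For large $V$ it contains the restriction of $(F_1,F_2,F_3)$, because a descending chain of closed subsets of a projective space with empty intersection is eventually empty. So it contains the generic point, which we now denote by $(G_t)$.

Let $(G_t+G_t')$ be another point over the same point of $\Spec Z(V)$. By $(*)$, the row and column spaces of $G_t'$ meet those of $G_t$ trivially. So the ranks of $G_t$ and $G_t'$ add, which forces $G_t'=0$.

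Let $(G_t')$ be an even or odd tangent vector to the fibre. By Lemma~\ref{support}(b) for $D_t$, the matrix $G_t'$ vanishes on the product of the left and right kernels of $G_t$. In particular it has rank at most $2\rho$, so $(*)$ applies again. Hence restriction to those kernels does not lower the rank of $G_t'$, and $G_t'=0$.

Thus the geometric generic fibre of $\Spec C(V)\to\Spec Z(V)$ is one reduced point. The local ring of $Z(V)$ at its generic point is artinian, so $C(V)/Z(V)$ vanishes there. Lemma~\ref{torsion} now shows that $C/Z$ is torsion.

Choose a non-zero ideal $\fa\subseteq Z$ with $\fa C_4\subseteq Z$, and a generating species $Q$ of $Z\otimes A$. Let $M$ be a finitely generated torsion-free $B$-module, and put $\widetilde M=M\otimes_ZC$. The kernel of $M\to\widetilde M$ is a quotient of the torsion module $\Tor_1^Z(M,C/Z)$, so it is zero. The module $\widetilde M$ is tame over $C\otimes A$. Since $\overline C$ is bounded, $\widetilde M$ is $Q$-tame by Lemma~\ref{remove}.

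Filter $\widetilde M$ by the $B$-modules $M_n=\sum_{j\le n}C_{4j}M$. Then $\bigoplus_{n\ge1}M_n/M_{n-1}$ is a finitely generated module over
\[
(Z/\fa)\otimes A\otimes\overline C ,
\]
where $\overline C_{4j}$ raises $n$ by $j$. This algebra is good by our assumption on $Z$. So the module is $Q$-tame, again by Lemma~\ref{remove}. It follows that $\widetilde M/M$ is $Q$-tame, and hence so is $M$. By Lemma~\ref{compare}, $B$ is good.
\end{proof}

We turn to relations in degrees two and three. Shifting a generator creates new generators of smaller degree, so here the generators of higher degree must be left unshifted.

For a bounded algebra $D$ in the sorts $V_\lambda$, let $e_d(D)$ be the maximum, over all points of $D$, of the total dimension of the supports $E_\lambda$ with $|\lambda|=d$. It is finite by Lemma~\ref{support}(a). Order the pairs $e(D)=(e_3(D),e_2(D))$ lexicographically. A point of $D\circ\bS$ is a point of $D$ on the spaces $S_\lambda(\bV)$. The elements of $E_\lambda^*$ are then $|\lambda|$-linear forms on $\bV_K$.

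\begin{proposition}\label{slice}
Let $B$ be a critical quotient of $A=(D\circ\bS)\otimes\Sym P$. Suppose that $(D'\circ\bS)\otimes\Sym P$ is good whenever $e(D')<e(D)$. Suppose also that, at the generic point $\xi$ of $B$, some $E_\lambda^*$ with $d=|\lambda|\in\{2,3\}$ contains a non-zero form of finite strength. Then $B$ is good.
\end{proposition}
\begin{proof}
Take $X$ and $\bR$ as in Proposition~\ref{stable}. Choose $\bR'\subseteq\bR$ of finite codimension on which the given form vanishes. For each $\lambda$ of size $d$, let $(r_\lambda|s_\lambda)$ be the dimension of the image of $S_\lambda(\bR')$ in $E_\lambda$. Then $\sum_\lambda(r_\lambda+s_\lambda)<e_d(D)$.

Write $A(V,V')$ for the algebra obtained by substituting $S_\lambda(V')$ in the sorts of degree $d$, and using $V$ everywhere else. For $R'\subseteq V'$, choose complements to the subspaces $S_\lambda(R')\subseteq S_\lambda(V')$. Let $\fh(R')\subseteq A(V,V')$ be the sum, over $|\lambda|=d$, of the isotypic components for $\GL(S_\lambda(R'))$ outside the $(r_\lambda|s_\lambda)$-hook. This is an ideal. It is also the sum of the images of the corresponding components under the sum maps $S_\lambda(V')\oplus S_\lambda(R')\to S_\lambda(V')$, because adding boxes keeps a partition outside a hook.

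The second description shows that $\fh(R')$ is independent of the complements. For $V'=V$, it also shows that $\fh(R')$ is the image of a two-sorted subspecies of $A(V\oplus R')$. By construction $\fh(\bR')$ vanishes at $\xi$. Since $\fp_{\bR'}=\fp_\bR$, so does $\fh(\bR)$. Imposing $\fh(R)$ on the model of Example~\ref{model}, we obtain a model $\CO$. We verify the hypothesis of Proposition~\ref{descent}.

Let $O=\Sym(V\otimes E^*)$, with its universal linear map $\ell\colon V\to E$. Put
\[
\widetilde A(V)=O(V)\otimes A(V,V\oplus E)/\fh(V\oplus0).
\]
Each $S_\lambda(V\oplus E)$ is the sum of $S_\lambda(V)$ and terms of smaller degree. So $\widetilde A=(D'\circ\bS)\otimes\Sym P$ for a bounded algebra $D'$. By Lemma~\ref{support}(a) we have $e_d(D')<e_d(D)$. If $d=2$ we also have $e_3(D')\le e_3(D)$, since each point of $D'$ gives a point of $D$ with the same supports in degree three. Hence $\widetilde A$ is good.

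The map $(1,\ell)\colon V\to V\oplus E$ gives a homomorphism $A\to\widetilde A$. Let $M$ be a finitely generated $B$-module. Let $\widetilde M$ be the quotient of $M\otimes_A\widetilde A$ by the equations $\ell(X)=0$. Choose a generating species $Q(V,V')$ for $A(V,V')$. The module $\widetilde M$ is tame and $O$ is bounded. So $\widetilde M$ is $Q(V,V\oplus E)$-tame, by Lemmas~\ref{remove} and~\ref{formal}(b).

Now put $V=R\oplus E$ and specialize $\ell$ to the projection. This operation on $O$-modules does not increase rank. It is exact, because $\GL(V)$ acts transitively on the open subscheme of surjections $V\to E$. After specializing we have
\[
V\oplus E=(1,\ell)V\oplus E',\qquad V\oplus0=R\oplus E' ,
\]
where $E'$ is a complement to $R$ in $V\oplus0$. Scaling $E'$ grades the specialized Koszul complex of $\widetilde M$. Its part of weight zero is the Koszul complex of $M\otimes_B\CO$ on $Q(V,V)$. So the homology of the latter has rank $O(\sqrt i)$, as required.
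\end{proof}

Propositions~\ref{independent}, \ref{quartic} and~\ref{slice} together give our main result.

\begin{theorem}\label{main}
Let $k$ have characteristic zero. Let $A$ be generated, over a bounded or composite algebra, by finitely many elements of degree at most four. Then every finitely generated $A$-module $M$ is noetherian. If $Q$ is a generating species of $A$, then the partitions occurring in $\Tor_i^{\Sym Q}(M,k)$ have Durfee squares of side $O(\sqrt i)$.
\end{theorem}
\begin{proof}
It suffices to show that every $A=(D\circ\bS)\otimes\Sym P$ of type $P$ is good. We use induction on the length of $P$, and then on $e(D)$. Let $B$ be a critical quotient of $A$, with generic point $\xi$.

Enlarge $\bS$ to a family $\bS'$ by adding the Schur functors of degree four. Then $A=D'\circ\bS'$, where $D'$ is obtained from $D$ by freely adjoining generators which are linear in the new sorts. So $D'$ is bounded. Regard $\xi$ as a point of $D'$, with ideal $\fp$ and supports $E_\lambda$. As in the proof of Lemma~\ref{support}(b), there is an embedding
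\[
(D'/\fp)\circ\bS'\ \subseteq\ K\otimes\Sym\Big(\bigoplus_\lambda S_\lambda\otimes E_\lambda^*\Big).
\]
The maps $S_\lambda(\bV_K)\to E_\lambda$ define a point of the larger algebra which extends $\xi$. If that point is faithful, then $B=(D'/\fp)\circ\bS'$, and Proposition~\ref{independent} applies.

Otherwise, by Lemma~\ref{strength}, some $E_\lambda^*$ contains a non-zero homogeneous form $F$ of finite strength. Necessarily $|\lambda|\ge2$. If $|\lambda|\le3$, Proposition~\ref{slice} applies.

If $|\lambda|=4$, then $F$ is a $K$-linear combination of the values of $\xi$ on isomorphic simple summands $S_0,\dots,S_m$ of $P$. We may assume that the coefficient of $S_0$ is $1$. The other coefficients extend $\xi$ to a point of $B[c_1,\dots,c_m]$. Let $S$ be the copy $S_0+\sum_jc_jS_j$ of $S_0$, and let $C$ be the quotient of $B[c_1,\dots,c_m]$ by the ideal generated by $\fp(F)\subseteq\Sym S$. Since $\xi$ extends to $C$, the algebra $B$ embeds in $C$.

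By Lemma~\ref{strength} we have $\fp(F)\ne0$. Moreover $C$ is a quotient of the tensor product of $\Sym S/\fp(F)$ with an algebra of type $P/S_0$. So $C$ is good by Proposition~\ref{quartic}, and $B$ is good by Lemma~\ref{constants}.
\end{proof}

\section{Examples of Theorem~\ref{main}}\label{applications}

\begin{example}
Let $P$ be a species of sets as in the Introduction, with structures only on sets of at most four elements. Then every submodule of a finitely generated $\FI_P$-module is finitely generated. So every finitely generated module has a resolution by modules induced from species of finite length. For instance, the complement of an injection may carry a perfect matching whose edges are coloured from a finite set, or a partition into ordered triples, or a partition into sets of size four.
\end{example}

\begin{example}
The diagonal is an exact faithful functor, so the theorem holds in any number of sorts. It applies to $\Sym(V_1\otimes V_2\otimes V_3)$, to $\Sym(V_1\otimes V_2\otimes V_3\otimes V_4)$, and to the algebra $\Sym(V_1\otimes V_2\otimes k^m)$ of $m$ generic matrices.
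\end{example}

\begin{corollary}
Consider a family of closed subschemes of the spaces of $m$-tuples of tensors of order at most four, which is functorial in linear maps of the underlying vector spaces. Its ideals are generated by the translates of finitely many polynomials. For each $i$, its $i$-th syzygies are generated in degrees bounded independently of the dimensions of those spaces.
\end{corollary}
\begin{proof}
The ideals form an ideal of a free algebra with generators of degree at most four. Apply Theorem~\ref{main} and Lemma~\ref{formal}(d).
\end{proof}

This covers the tensors of order three and slice rank at most $r$. It also covers the closures of the sets of quartics of strength at most $r$, and of tensors of order four and partition rank at most $r$. Draisma's theorem gives bounded equations for these sets. The corollary gives bounded generators for their ideals.

\begin{example}
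A purely odd $P$ gives an exterior algebra. So $\Lambda(P)\otimes\Sym(Q)$ is noetherian for all ordinary species $P$ and $Q$ of finite length and degree at most four.
\end{example}

\begin{example}
The exponent in the bound $O(\sqrt i)$ cannot be improved. For the residue field of $\Sym(V\otimes V)$ we have $\Tor_i=\Lambda^i(V\otimes V)$. When $i=n^2$, this contains $S_\lambda\otimes S_\lambda$ for the square $\lambda$ of side $n$.
\end{example}

\section{When the degree exceeds four}\label{five}

Sections~\ref{subspace} to~\ref{free} place no restriction on degrees. What is missing in higher degree is a replacement for the second half of the proof of Proposition~\ref{quartic}. Consider a quintic $q_1g_1+q_2g_2$, with quadrics $q_i$ and cubics $g_i$. For any linear form $\ell$, it is unchanged by
\[
(g_1,g_2)\longmapsto(g_1+q_2\ell,\ g_2-q_1\ell).
\]
So the quintic does not determine the matrix $q_1\otimes g_1+q_2\otimes g_2$. Both assertions about $Z\subseteq C$ then fail: $C/Z$ is not torsion, and $C/Z_+C$ is not bounded. I see no reason to expect a counterexample here, but the general question is not settled by this paper.

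\appendix
\section{A general result on Grassmannians}\label{app}

Fix $E=k^{r|s}$ and $G=\GL(E)$, and consider surjections $\ell\colon V\to E$ with kernel $R$. A species $M$ gives a representation $M(V)$ of the group of automorphisms of $V$ which preserve $R$. It is natural in linear maps over $E$. Let $\CP$ be the category of all subquotients of such representations.

After splitting $\ell$, an object $\CG$ becomes a representation of $\GL(R)\times G$. As such it is a sum of terms $S_\lambda R\otimes S_\mu E$, up to parity. This term has \emph{degree} $|\lambda|+|\mu|$. The \emph{rank} of $\CG$ is computed from the partitions $\lambda$ alone. Call $\CG$ \emph{typical} when every $\mu$ contains the rectangle with $r$ rows and $s$ columns. Typical objects are closed under subquotients, and under tensoring with arbitrary objects. For such $\mu$, the representation $S_\mu E$ is typical in the sense of Kac. So it and its dual are projective among rational representations of $G$; see \cite{BR,Kac}.

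Each $\CG$ defines a homogeneous quasi-coherent sheaf on $\Gr(V)$. For $T=S_\mu E$, let $\Gamma_T$ be right adjoint to the functor $M\mapsto M\otimes T$ from species to $\CP$. Put $\Gamma=\Gamma_k$. Its derived functors are formed in $\CP$. In general they differ from sheaf cohomology, which Sam and Snowden \cite{SS24} showed to be large even for the structure sheaf. This is the reason for using typical objects.

\begin{proposition}\label{grass}
\begin{enumerate}
\item[(a)] The functor $\mathrm R\Gamma$ preserves degrees and commutes with tensoring by a species. For an algebra $B$, it takes $B$-modules to complexes of $B$-modules which are bounded in each degree. It preserves finite generation over $B_0$.
\item[(b)] If $\CG$ has rank at most $\rho$, then $\mathrm R^j\Gamma\CG$ has rank at most $\rho+r+s$. It vanishes for $j>(r+1)(s+1)+(r+s+2)\rho$.
\item[(c)] Let $V=k^{m|m}$ with $m>r+s+j$. Then
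\[
(\Gamma_T\CG)(V)\cong H^0(\Gr(V),T^*\otimes\CG).
\]
If $\CG$ is typical, then also $(\mathrm R^j\Gamma\CG)(V)\cong H^j(\Gr(V),\CG)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Define $I(S_\lambda R\otimes S_\mu E)=S_\lambda V\otimes S_\mu E$. Then $I$ is right adjoint to restriction to $\GL(R)\times G$. The unit is induced by $(1,\ell)\colon V\to V\oplus E$, and the counit by the projection $V\to R$. Restriction is exact and lands in a semisimple category. So the objects $U\otimes S_\mu E$, with $U$ a species, are injective. The composite $\Gamma I$ is right adjoint to $M\mapsto M(R\oplus E)$, which gives $\Gamma(U\otimes S_\mu E)=U\otimes S_\mu$ for $\mu$ in the $(r|s)$-hook. More generally, the same adjunction gives
\begin{equation}\label{sections}
\Gamma_T(U\otimes S_\mu E)=U\otimes\bigoplus_\nu S_\nu\otimes\Hom_G(S_\nu E\otimes T,S_\mu E).
\end{equation}
The unit $\CG\to I\CG$ is injective and respects $B$-module structures. In each degree, its cokernel has smaller degree in $R$. Iterating, we obtain a functorial injective resolution which is finite in each degree. Part (a) follows.

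(b) Filtering by degree in $E$, we may assume that $\CG=S_\lambda R\otimes S_\mu E$. Let $W$ and $W'$ be large auxiliary even spaces. Then $\CG$ is the multiplicity space of $S_{\lambda'}W\otimes S_\mu W'$ in $\Lambda(R\otimes W)\otimes\Sym(E\otimes W')$. The latter has the injective resolution
\[
\Lambda(V\otimes W)\otimes\Sym(E\otimes W)\otimes\Sym(E\otimes W'),
\]
with the Koszul differential induced by $\ell$. Applying $\Gamma$ gives the Koszul complex $\Lambda(V\otimes W)\otimes C/J$. Here $C=\Sym(V\otimes(W\oplus W'))$, and $J$ is the sum of the components $S_\nu V\otimes S_\nu(W\oplus W')$ with $\nu$ outside the $(r|s)$-hook. The term $\Lambda^i$ contributes in cohomological degree $j=|\lambda|-i$. The relevant multiplicity spaces are sums of terms $S_\alpha\otimes S_\nu$ with $\alpha\subseteq\lambda$ and $\nu$ in the hook. This gives the bound on rank.

Put $a=r+1$ and $b=s+1$. The ideal $J$ is generated by the component for the rectangle with $a$ rows and $b$ columns. Raicu and Weyman \cite{RW} computed its minimal resolution. We use the following consequence of their formula. If $S_\alpha V\otimes S_\beta(W\oplus W')$ occurs in $\Tor_i^C(C/J,k)$ with $i\ge1$, then there is a $q\ge0$ such that $\beta$ contains the rectangle with $a+q$ rows and $b+q$ columns, and
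\[
|\beta|-i\le ab+(a+b)q .
\]
By the minimal resolution, $H_i(V\otimes W;C/J)$ is a subquotient of $\Tor_i^C(C/J,k)\otimes\Sym(V\otimes W')$. Suppose it contains $S_{\lambda'}W\otimes S_\mu W'$, with $i\ge1$. Then some such $S_\beta(W\oplus W')$ contains $S_{\lambda'}W\otimes S_{\mu_0}W'$ with $\mu_0\subseteq\mu$. So $\beta$ lies in the $(r+\rho\,|\,s+\rho)$-hook, whence $q\le\rho$. Therefore
\[
j=|\lambda|-i\le|\beta|-i\le ab+(a+b)\rho .
\]
For $i=0$ only the empty partition $\lambda$ occurs, and then $j=0$.

(c) The scheme of surjections $V\to E$ is a locally trivial $G$-torsor over $\Gr(V)$. Its complement in $\Hom(V,E)$ has codimension at least $m-r-s+1\ge j+2$. So its ring of functions is $\bigoplus_\nu S_\nu V\otimes(S_\nu E)^*$, and its structure sheaf has no cohomology in degrees $1,\dots,j$.

Comparing with \eqref{sections}, we see that the natural map $(\Gamma_T\CG)(V)\to H^0(\Gr(V),T^*\otimes\CG)$ is invertible for $\CG=U\otimes S_\mu E$. By left exactness it is invertible for all $\CG$. If $S_\mu E$ is typical, then $(-\otimes S_\mu E)^G$ is exact. So $U\otimes S_\mu E$ has no cohomology on $\Gr(V)$ in degrees $1,\dots,j$. For typical $\CG$, the resolution constructed in (a) consists of sums of such objects. It therefore computes both $(\mathrm R^j\Gamma\CG)(V)$ and $H^j(\Gr(V),\CG)$.
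\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} A. Berele and A. Regev, Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras, \emph{Adv. Math.} 64 (1987).

\bibitem{BDE} A. Bik, J. Draisma and R. H. Eggermont, Polynomials and tensors of bounded strength, \emph{Commun. Contemp. Math.} 21 (2019).

\bibitem{CEF} T. Church, J. S. Ellenberg and B. Farb, FI-modules and stability for representations of symmetric groups, \emph{Duke Math. J.} 164 (2015).

\bibitem{CEFN} T. Church, J. S. Ellenberg, B. Farb and R. Nagpal, FI-modules over Noetherian rings, \emph{Geom. Topol.} 18 (2014).

\bibitem{DES} H. Derksen, R. H. Eggermont and A. Snowden, Topological noetherianity for cubic polynomials, \emph{Algebra Number Theory} 11 (2017).

\bibitem{Draisma} J. Draisma, Topological Noetherianity of polynomial functors, \emph{J. Amer. Math. Soc.} 32 (2019).

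\bibitem{Ga} K. Ganapathy, Non-noetherian GL-algebras in characteristic two, preprint (2024).

\bibitem{Ga26} K. Ganapathy, Axiomatics for generic categories in positive characteristic, arXiv:2609.00302.

\bibitem{Joyal} A. Joyal, Une th\'eorie combinatoire des s\'eries formelles, \emph{Adv. Math.} 42 (1981).

\bibitem{Kac} V. G. Kac, Representations of classical Lie superalgebras, in \emph{Lecture Notes in Math.} 676, Springer (1978).

\bibitem{LS} S. Lack and R. Street, Combinatorial categorical equivalences of Dold--Kan type, \emph{J. Pure Appl. Algebra} 219 (2015); arXiv:1402.7151.

\bibitem{Li} L. Li, Standard modules and Dold--Kan correspondences for generalized Reedy categories, arXiv:2607.12499.

\bibitem{Nagpal} R. Nagpal, \emph{FI-modules and the cohomology of modular representations of symmetric groups}, Ph.D. thesis, University of Wisconsin--Madison (2015).

\bibitem{NSS16} R. Nagpal, S. V Sam and A. Snowden, Noetherianity of some degree two twisted commutative algebras, \emph{Selecta Math.} 22 (2016).

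\bibitem{NSS19} R. Nagpal, S. V Sam and A. Snowden, Noetherianity of some degree two twisted skew-commutative algebras, \emph{Selecta Math.} 25 (2019).

\bibitem{RW} C. Raicu and J. Weyman, The syzygies of some thickenings of determinantal varieties, \emph{Proc. Amer. Math. Soc.} 145 (2017).

\bibitem{SS12} S. V Sam and A. Snowden, Introduction to twisted commutative algebras, arXiv:1209.5122.

\bibitem{SS24} S. V Sam and A. Snowden, Cohomology of flag supervarieties and resolutions of determinantal ideals, \emph{Algebr. Geom.} 11 (2024).

\bibitem{Sn13} A. Snowden, Syzygies of Segre embeddings and $\Delta$-modules, \emph{Duke Math. J.} 162 (2013).

\bibitem{Sn21} A. Snowden, Stable representation theory: beyond the classical groups, preprint (2021).

\bibitem{Sn24} A. Snowden, The spectrum of a twisted commutative algebra, \emph{Proc. Lond. Math. Soc.} 128 (2024).

\bibitem{Walde} T. Walde, Homotopy coherent theorems of Dold--Kan type, arXiv:1912.06368.

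\bibitem{Weyman} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge University Press (2003).

\end{thebibliography}

\end{document}
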